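\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}

\begin{document}

\title[Nevanlinna--Pick interpolation on the tridisk]{Nevanlinna--Pick interpolation on the tridisk: partially Cayley inner functions and undecidability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On the disk and on the bidisk, a finite Nevanlinna--Pick problem is solvable exactly when a certain linear matrix inequality is feasible. We show that no effective finite criterion exists on the tridisk: the solvable scalar problems with algebraic data do not form a recursively enumerable set. Hence solvability on $\D^d$ is decidable if and only if $d\le2$. The proof uses functions whose real part is nonnegative on the torus and vanishes on prescribed parts of finitely many two-dimensional subtori. Finitely many interpolation conditions force a degree bound on their perturbations. Residues convert this bound into linear functional equations which simulate a counter machine.
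\end{abstract}

\maketitle

\section{Introduction}

In 1916, G. Pick \cite{Pi} settled the case $d=1$ of the following problem. Let $\mathcal S_d$ be the Schur class, consisting of the holomorphic functions of modulus at most one on the polydisk $\D^d$. Given distinct nodes $z^{(1)},\ldots,z^{(r)}\in\D^d$ and values $w_1,\ldots,w_r\in\C$, decide whether some $f\in\mathcal S_d$ satisfies
\begin{equation}\label{eq:pick}
f(z^{(j)})=w_j,\qquad j=1,\ldots,r.
\end{equation}
If so, the problem is called \emph{solvable}. Agler extended Pick's answer to two variables.

\begin{thm}[\cite{Pi,AM}]\label{thm:agler}
Let $d\le2$. The following statements are equivalent:
\begin{itemize}
\item[(1)] Problem \eqref{eq:pick} is solvable.
\item[(2)] There exist positive semidefinite $r\times r$ matrices $P^1,\ldots,P^d$ such that
$$1-w_j\overline{w_l}=\sum_{k=1}^d\Big(1-z^{(j)}_k\overline{z^{(l)}_k}\Big)P^k_{jl},\qquad j,l=1,\ldots,r.$$
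\end{itemize}
\end{thm}

In particular, the solvable data on the bidisk form a semialgebraic set; see Cole and Wermer \cite{CW}. For $d\ge3$, condition (2) describes interpolation in the smaller Schur--Agler class. It is still equivalent to (1) for three nodes, by the work of Kosi\'nski \cite{Ko} and Knese \cite{Kn2}; see \cite{KM} for recent results on that case. The general criteria in \cite{DS,GM} involve infinite-dimensional spaces or infinitely many steps. Knese's survey \cite[Section 3]{Kn3} records the open problem of finding an interpolation theorem for $d\ge3$, meaning a reduction of \eqref{eq:pick} to a finite-dimensional search.

We prove that no effective reduction of this kind exists, already for $d=3$. Call the data in \eqref{eq:pick} \emph{algebraic} if the values and the coordinates of the nodes are algebraic numbers.

\begin{thm}\label{thm:main}
The following statements are equivalent:
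\begin{itemize}
\item[(0)] $d\le2$.
\item[(1)] There is an algorithm which decides whether a problem \eqref{eq:pick} on $\D^d$ with algebraic data is solvable.
\item[(2)] The solvable problems on $\D^d$ with algebraic data form a recursively enumerable set.
\end{itemize}
\end{thm}

Here (0)$\Rightarrow$(1) follows from Theorem \ref{thm:agler} and Tarski's decision procedure for the real field, and (1)$\Rightarrow$(2) is trivial. Appending zero coordinates to the nodes does not affect solvability. Thus our task is to disprove (2) for $d=3$.

One step of the method has a parallel in the paper of Ball and Kaliuzhnyi-Verbovetskyi \cite{BKV} on \emph{Cayley inner}, or lossless, functions, whose real part is nonnegative and vanishes on the distinguished boundary. Their finite-dimensional realizations rest on an argument due in the scalar case to Knese \cite{Kn1}. One restricts to disks through the origin and takes a zeroth Fourier coefficient; positivity then turns the boundary identity into a degree bound \cite[Theorem 2.3]{BKV}. We use a similar argument on two-dimensional tori on which a function is lossless only when one coordinate lies in certain arcs. The degree in the other coordinate is then bounded, while the coefficients remain infinite-dimensional. Two families of such tori, with different free coordinates, meet along circles, and there the coefficients are coupled by functional equations.

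Two ideas are borrowed from other work. The encoding of an iteration of integers by linear equations for a series goes back to Berg and Meinardus \cite{BM}; compare the undecidability results of Conway \cite{Co} and of Denef and Lipshitz \cite{DL}. Formula \eqref{eq:F} is a localized form of the Pfister--Rudin construction of rational inner functions \cite[Theorem 5.5.1]{Ru}.

Section \ref{S:mach} translates a machine into a problem about measures on segments in $\T^3$. Section \ref{S:model} attaches interpolation problems to these segments and reduces Theorem \ref{thm:main} to Theorem \ref{thm:red}. The latter is proved in Sections \ref{S:rigid}--\ref{S:nodes}.

We write $\deg$ for the multidegree of a polynomial. A function \emph{vanishes to order} $N$ if its derivatives of order less than $N$ vanish. Trigonometric polynomials are identified with Laurent polynomials. By $\cA^r$ we denote the holomorphic functions which are $C^r$ on the closed disk or polydisk.

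\section{Counter machines and balanced measures}\label{S:mach}

A \emph{counter machine} has finitely many states, including an initial state $q_0$ and a halting state. Its memory is a positive integer, initially $1$, whose prime exponents are the counters. Each nonhalting state carries a prime $p$ and one of two instructions: multiply by $p$ and go to $q'$; or, divide by $p$ and go to $q'$ if this is possible, and otherwise go to $q''$. The machines which never halt do not form a recursively enumerable set \cite{Mi}.

Fix a machine $\mathsf M$, and let $(q_s,n_s)$ be its state and memory at time $s$. We may assume that
\begin{equation}\label{eq:slow}
\log n_s=O(\sqrt s).
\end{equation}
Indeed, after each instruction we can increase a new counter by one and then move its content to a second new counter and back.

A \emph{refinement system} is a finite set of equations
$$\sum_j\pm(\phi_j)_*Y_{k_j}=0.$$
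The $\phi_j$ are increasing affine maps of $\mathbb R$ with rational coefficients. The unknowns are real measures supported in $[0,1]$ with bounded densities, which we identify with their densities.

\begin{lem}\label{lem:ref}
One can compute a refinement system with a distinguished unknown $B$ with the following properties. If $\mathsf M$ halts, then $B=0$ in every solution. Otherwise there is an infinite-dimensional space of solutions in $C^\infty(\mathbb R)$, each determined by its component $B$.
\end{lem}

\begin{proof}
Let $\phi_{p,j}(\xi)=(\xi+j)/p$ and $T_p=\frac1p\sum_{j=0}^{p-1}(\phi_{p,j})_*$. Then $T_pY(\xi)=Y(\{p\xi\})$ on $[0,1]$, so $T_p$ is an isometry of $L^2[0,1]$. The orthogonal complement $\mathcal N_p$ of its range consists of the functions $\sum_{j\ge1}((\phi_{p,j})_*-(\phi_{p,0})_*)Z_j$. Membership in $\mathcal N_p$ is therefore expressed by an equation with additional unknowns.

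Require $B\in\mathcal N_p$ for every prime used by $\mathsf M$. Introduce an unknown $X_q$ for each state. A multiplication state sends the output $T_pX_q$ to $q'$. For a division state require $X_q=T_pX_q'+X_q''$ with $X_q''\in\mathcal N_p$; it sends $X'_q$ to $q'$ and $X''_q$ to $q''$. Require
\begin{equation}\label{eq:flow}
X_q=\delta_{q,q_0}B+\tfrac13(\text{the sum of the outputs sent to }q),
\end{equation}
and finally $X_q=0$ for the halting state. After clearing denominators and repeating terms, this is a refinement system.

The right-hand side of \eqref{eq:flow} is a strict contraction for the norm $\sum_q\|X_q\|_2$. Also, $B(\{n\xi\})$ lies in the range of $T_p$ if $p\mid n$, and in $\mathcal N_p$ otherwise. Hence the only solution of \eqref{eq:flow} is
\begin{equation}\label{eq:run}
X_q(\xi)=\sum_{s\colon q_s=q}3^{-s}B(\{n_s\xi\}),\qquad 0\le\xi\le1.
\end{equation}
If $\mathsf M$ halts, the last requirement gives $B=0$.

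Otherwise, let $P$ be the product of the primes used. Obtain $B$ from any real function in $C_c^\infty(0,1/P)$ by taking differences with all the steps $1/p$, modulo $1$. This operation is injective. By \eqref{eq:slow}, the series \eqref{eq:run} converge with all derivatives. Their terms vanish to infinite order at the multiples of $1/P$, so all the unknowns are smooth on $\mathbb R$.
\end{proof}

Adjoin the equation $B-B=0$, the negative of each equation, and enough equations $Y-Y=0$. We may then assume that every unknown occurs exactly $\ell\ge2$ times with each sign.

We encode the system by a bipartite multigraph with vertices of types 1 and 2. Each edge $e$ carries a rational affine map $\xi_2=\phi_e(\xi_1)$, from its end of type 1 to its end of type 2, with slope $\lambda_e\in[3/4,4/3]$.
\begin{itemize}
\item Each unknown has $2\ell-1$ \emph{centers} of type 2 and $2\ell$ \emph{ports} of type 1, numbered from $0$. Each center is joined to each port by an edge carrying the identity. Even ports represent the occurrences with a plus sign, and odd ports the others.
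\item Each equation has a vertex of type 1. The port of an occurrence $\pm\phi_*Y$ is joined to it by a path through new vertices, along which the maps or their inverses compose to $\phi$. Each edge of the path is then replaced by a \emph{bundle} of $2\ell-1$ parallel copies.
\item The first adjoined equation $B-B=0$ is treated differently: we identify ports $0$ and $1$ of $B$ and attach no path to them.
\end{itemize}
Give each center the interval $I_w=[0,1]$. Give every other vertex a closed rational interval $I_w$ large enough to contain all the images of $[0,1]$ along the paths.

Choose $b_0\in\mathbb N$ so that all the numbers
$$a_{e,1}=(4\lambda_e-3)b_0,\qquad a_{e,2}=(4\lambda_e^{-1}-3)b_0$$
are integers. Put $b=7b_0$ and $\alpha=3b_0$. Then
\begin{equation}\label{eq:window}
0\le a_{e,k}<\alpha<b/2.
\end{equation}
Assign a \emph{position} $p_w$ to every vertex, and a \emph{label} to every center and every edge of a bundle. These are distinct $N_0$-th roots of unity different from $1$, to be specified in Section \ref{S:model}. The edge from a center with label $c$ to port $j$ gets the label $c\omega^j$, where $\omega=e^{\pi i/\ell}$. An edge $e$ with ends $w_1,w_2$ and label $c_e$ defines the segment
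$$\Gamma_e=\big\{(p_{w_1}e^{i\epsilon\xi_1},\,p_{w_2}e^{i\epsilon\xi_2},\,c_ee^{i\epsilon\alpha(\xi_1+\xi_2)})\colon\ \xi_k\in I_{w_k},\ \xi_2=\phi_e(\xi_1)\big\}.$$
Here $\epsilon>0$ is a small rational multiple of $\pi$. Let $E_k\subset\T$ be the union of the disjoint arcs $p_w\exp(i\epsilon I_w)$ over the vertices of type $k$. A real measure $\nu$ on $\bigcup\Gamma_e$ with bounded density is \emph{balanced} if its push-forwards by the first two coordinates satisfy
\begin{equation}\label{eq:bal}
(z_k)_*(z_3^j\nu)=0,\qquad k=1,2,\quad |j|<\ell.
\end{equation}

\begin{lem}\label{lem:bal}
One can compute an edge $e_*$ with the following properties. If $\mathsf M$ halts, every balanced measure vanishes on $\Gamma_{e_*}$. Otherwise there is an infinite-dimensional space $\mathcal V$ of balanced measures, each determined by its restriction to $\Gamma_{e_*}$, whose densities are smooth and vanish to infinite order at the ends of the segments.
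\end{lem}

\begin{proof}
Any $2\ell-1$ distinct labels $c_l$ have unique \emph{weights} $\vartheta_l$ with $\sum_l\vartheta_lc_l^j=\delta_{j0}$ for $|j|<\ell$. The weights are real. Let $e_*$ be an edge at a center of $B$ with nonzero weight.

At a center $w$, condition \eqref{eq:bal} says that the edge to port $j$ carries $(-1)^jY_w$, for one measure $Y_w$ on $[0,1]$. Define each unknown as the sum of the $Y_w$ over its centers. The conditions with $j=0$ at the remaining vertices imply the refinement system. At the identified ports of $B$ we have $(1-\omega^j)\sum_wc_w^jY_w=0$ for $|j|<\ell$, so $Y_w=\vartheta_wB$. This proves the first assertion.

Conversely, given a solution of the system, distribute each unknown among its centers, and the measure transported along each bundle among its edges, according to the weights. The result is balanced.
\end{proof}

\section{The model function and its interpolation problems}\label{S:model}

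For $k\in\{1,2\}$ we use the coordinates
$$x=z_k,\qquad v=z_{3-k},\qquad t=z_3.$$
When $k$ is fixed we omit it as a subscript, and a prime marks the object with subscript $3-k$. A \emph{sheet} of type $k$ is a surface $\{t=\eta x^{-a}v^b\}\subset\T^3$, with $\eta$ a root of unity. We multiply its binomial $x^at-\eta v^b$ by a root of unity so that the resulting polynomial $s$ satisfies $\bar s=z^{-\deg s}s$ on $\T^3$.

Each $\Gamma_e$ lies in one sheet of type $k$ with $a=a_{e,k}$. Put $\sigma_k=\sum_ea_{e,k}\ge2$. We add sheets with $a=0$ until there are $m$ \emph{main} sheets of each type. We then add one \emph{auxiliary} sheet of each type, also with $a=0$. We require that
\begin{itemize}
\item[(G)] over $E_1\times E_2$ the sheets are pairwise disjoint, except that the two sheets of an edge $e$ meet along $\Gamma_e$.
\end{itemize}

To arrange this, first let $\epsilon=0$. Over the positions $(p_{u_1},p_{u_2})$ of two vertices, the sheet of type $k$ of $e$ has height
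$$t=c_e(p_{w_k}/p_{u_k})^{a_{e,k}}(p_{u_{3-k}}/p_{w_{3-k}})^b.$$
Take a large prime $N_0>b(2\ell+1)$. For different edges at one center, the heights differ by a nontrivial power of $\omega$ times an $N_0$-th root of unity, so they are distinct. Any other unwanted equality of heights is a nontrivial monomial relation among the positions and labels. By counting, all of these can be avoided.

Next choose $m\equiv\ell\pmod{\ell N_0}$ so large that the inequalities stated below for large $m$ hold. They do not involve the later choices. Choose the added sheets one at a time, avoiding finitely many values of $\eta$. Then (G) holds for small $\epsilon$. We also require, for normalized length,
\begin{equation}\label{eq:short}
\sigma_1|E_1|+\sigma_2|E_2|<1.
\end{equation}

Let $W_k$ be the product of the binomials of the main sheets of type $k$, and let $H_k$ be the binomial of the auxiliary sheet. Set
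\begin{gather*}
Q_k=H_kW_k,\qquad R=Q_1Q_2,\qquad \rho=b(2m+1)-2,\qquad\tau=2m-2\ell,\\
y=x^{-\alpha\tau}v^\rho t^\tau,\qquad n=(\sigma_1+\rho,\ \sigma_2+\rho,\ m+1+\tau).
\end{gather*}
Since $2\ell N_0\mid\tau$ and $N_0\nmid\rho$, for small $\epsilon$ we have
\begin{equation}\label{eq:onseg}
z_3^\tau=(z_1z_2)^{\alpha\tau},\qquad y_k=z_{3-k}^{\rho+\alpha\tau}\ne1\qquad\text{on every }\Gamma_e.
\end{equation}

A \emph{positive circle} is a curve $\zeta\mapsto(p_j\zeta^{\gamma_j})_{j=1}^3$, $\zeta\in\T$, where $p\in\T^3$ and the direction $\gamma$ has positive integer entries. It bounds an analytic disk in $\D^3$. Two sheets of different types meet transversally in \emph{crossing circles}, which we call main if both sheets are main. In the coordinates $(x,v,t)$, the crossing circles and the level curves of $y$ on a sheet have, respectively, the directions
$$(b+a',\ b+a,\ b^2-aa'),\qquad(\rho+b\tau,\ (\alpha+a)\tau,\ b\alpha\tau-a\rho).$$
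By \eqref{eq:window}, both are positive for large $m$, and $y$ is nonconstant on every crossing circle. Let $\Delta_*$ be the disk bounded by the crossing circle through $\Gamma_{e_*}$.

Let $\Phi(x)$ be the outer function with $|\Phi(0)|=1$ whose argument is $0$ on $E$ and $\pi/4$ on $\T\setminus E$. It is a root of unity times $\prod(1-\bar\xi x)^{\pm1/4}$, where $\xi$ runs over the endpoints of $E$. Put
$$c(x)=\Phi(x)^2\prod_\xi|x-\xi|^{100}.$$
Thus $c\ge0$ on $E$ and $-ic\ge0$ off $E$.

On $\T^3$, the function $|W|^2$ depends only on $x$ and on the angle $\theta$ defined by $t=\eta_0e^{i\theta}v^b$, where $t=\eta_0v^b$ is the auxiliary sheet. Write $|W|^2=w_0(x)+w_1(x)\theta+O(\theta^2)$, and put
$$\psi=w_0^2,\qquad\chi=(w_0-w_1\sin\theta)|W|^2.$$
Then $\psi\not\equiv0$, $\chi=O(|W|^2)$ and $\psi-\chi=O(|H|^2)$. Define
\begin{align*}
L&=c\psi\big((\psi-\chi)|1-y|^2-i\chi|1+iy|^2\big),\\
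V&=|Q|^2+\psi^2|H|^2|1-y|^2\Re c+\psi^2|W|^2|1+iy|^2\Im c,\\
K^0&=|Q_2|^2L_1+|Q_1|^2L_2+C_0|R|^2.
\end{align*}

\begin{lem}\label{lem:model}
We have $z^nK^0\in\cA^{50}$. One can compute an integer $C_0$ for which
\begin{equation}\label{eq:lower}
\Re K^0\ge|R|^2+\tfrac18\big(|Q_2|^2\widehat V_1+|Q_1|^2\widehat V_2\big)\quad\text{on }\T^3,
\end{equation}
where $\widehat V_k=4^{-m}V_k$.
\end{lem}

\begin{proof}
Expanding,
$$L=c\psi\big(-\psi y^{-1}+2(\psi-\chi-i\chi)+(2\chi-\psi)y\big).$$
The degrees of $Q'$ in $x,v,t$ are $b(m+1),\sigma',m+1$, and $\chi$ has degree at most $m+1$ in $\theta$. For large $m$, the exponents of $v$ and $t$ in $|Q'|^2L$ are therefore at least $-\sigma'-\rho$ and $-m-1-\tau$. The exponents of $x$ are at least $-bm-2\alpha m-O(1)$, with $O(1)$ independent of $m$. This exceeds $-\rho$ for large $m$ because $2\alpha<b$. Also $\deg R\le n$, which proves the first assertion.

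If $|\chi|\le\psi/2$, then $\psi(\psi-\chi)\ge\psi^2|H|^2/8$. Otherwise $\psi=O(|W|^2)$, and both sides of this inequality are $O(|Q|^2)$. The same argument gives $\psi\chi\ge\frac12 4^{-m}\psi^2|W|^2-O(|Q|^2)$. All the constants are computable, and \eqref{eq:lower} follows.
\end{proof}

On a sheet of type $k$ we have
\begin{equation}\label{eq:restr}
K^0=\begin{cases}c\psi^2|Q'|^2|1-y|^2&\text{if it is main},\\-ic\psi^2|Q'|^2|1+iy|^2&\text{if it is auxiliary}.\end{cases}
\end{equation}
So $\Re K^0=0$ on the main sheets for $x\notin E$, and on the auxiliary sheet for $x\in E$. We call these the \emph{lossless parts} of the sheets.

We shall perturb $K^0$ by functions $D=iz^{-n}Rg$. With $g^*=z^{2n-\deg R}\bar g$, we have
\begin{equation}\label{eq:ReD}
2\Re D=iz^{-n}R\,(g-g^*)\quad\text{on }\T^3.
\end{equation}
Put $\beta=bm+\sigma'-2$. For large $m$ we have $bm\le\beta\le b\tau$ and $\tau\ge m+2$. Let $\cP$ be the $\C(x)$-vector space of polynomials in $(v,t)$ of bidegree at most $(\beta,\tau)$. The formula $A^\sharp=-y^{-1}A^*$ defines an antilinear involution of $\cP$, and
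\begin{equation}\label{eq:sharp}
((1-y)A)^*=(1-y)A^\sharp,\qquad((1+iy)A)^*=(1+iy)\,iA^\sharp.
\end{equation}

On the main crossing circles, define rational $1$-forms by
$$\varpi\wedge dW_1\wedge dW_2=\frac{dz_1\wedge dz_2\wedge dz_3}{z_1z_2z_3},\qquad
\Xi_j=\frac{vt^{\ell+j}\varpi}{1-y},\qquad
\Xi=\frac{z_1z_2z_3^\ell\,\varpi}{(1-y_1)(1-y_2)}.$$
We have $\bar\varpi=-z^{\deg W_1W_2}\varpi$. Comparing exponents shows that $\overline{g\Xi_j}$ equals $g^*\Xi_{-j}$ times a fixed monomial in $x$. On the segments, \eqref{eq:onseg} gives
\begin{equation}\label{eq:Xi}
t^j\Xi=\frac{x}{1-x^{\rho+\alpha\tau}}\,\Xi_j,\qquad\overline{g\Xi}=-g^*\Xi.
\end{equation}
Let $\tr_x$ denote the push-forward by $x$, summed over all main crossing circles.

\begin{lem}\label{lem:res}
A family $g$ of rational functions on the main crossing circles is the restriction of $(1-y)A$ for some $A\in\cP$ if and only if
\begin{equation}\label{eq:trace}
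\tr_x(g\Xi_j)=0,\qquad|j|<\ell.
\end{equation}
The same holds after extension of scalars from $\C(x)$.
\end{lem}

\begin{proof}
For generic $x$, the curves $W=0$ and $W'=0$ in $\mathbb P^1\times\mathbb P^1$ have bidegrees $(bm,m)$ and $(\sigma',m)$. They meet transversally in a set $Z\subset(\C^*)^2$. The residue theorem \cite[Chapter 5]{GH} says that the sum over $Z$ of $P/\det\frac{\partial(W,W')}{\partial(v,t)}$ vanishes for every polynomial $P$ of bidegree at most $(\beta,2m-2)$. Taking $P=At^{\ell+j-1}$ gives \eqref{eq:trace}.

These $2\ell-1$ conditions are independent, because $t$ takes at least $2\ell-1$ values on $Z$. On the other hand, $\mathcal O(\sigma'-2,m-2\ell)$ and $\mathcal O(bm-2,m-2\ell)$ have no first cohomology. By the Koszul resolution of $Z$, the cokernel of evaluation on $Z$ has dimension at most $\dim H^2(\mathcal O(-2,-2\ell))=2\ell-1$.
\end{proof}

Compute a rational $\delta_0>0$ with $\delta_0|K^0|^2\le1$ on $\T^3$. For $0<\delta\le\delta_0$ put
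$$f_\delta=z^{n+\deg R}\big(1-\delta|R|^2K^0\big).$$
This function is algebraic over $\overline{\mathbb Q}(z)$. It belongs to $\mathcal S_3$ by Lemma \ref{lem:model} and the identity
\begin{equation}\label{eq:gap}
1-\big|1-\delta|R|^2K\big|^2=\delta|R|^2\big(2\Re K-\delta|R|^2|K|^2\big).
\end{equation}

For $\mu\in\T^2$ let $\Lambda_\mu(\zeta)=(\zeta,\mu_1\zeta,\mu_2\zeta^b)$. Let $\varrho$ be the maximum of the three coordinate pseudohyperbolic distances on $\D^3$. A \emph{test of order $N$} consists of the following algebraic data:
\begin{itemize}
\item a rational $\delta\in(0,\delta_0]$;
\item a finite set $\mathcal M\subset\T^2$ on which no nonzero polynomial of total degree at most $bN$ vanishes;
\item finite Blaschke products $B_\mu$, $\mu\in\mathcal M$, such that $B_\mu-f_\delta\circ\Lambda_\mu$ vanishes to order $bN$ at $0$;
\item a point $p\in\Delta_*$, a point $\tilde p\in\D^3$ outside the disks $\Lambda_\mu(\D)$, $\mu\in\mathcal M$, and a number $\tilde w$ with $|\tilde w-f_\delta(\tilde p)|>2\varrho(p,\tilde p)^7$.
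\end{itemize}
Its interpolation problem is
\begin{equation}\label{eq:test}
f(\tilde p)=\tilde w,\qquad f(\Lambda_\mu(1/j))=B_\mu(1/j)\quad(\mu\in\mathcal M,\ 2\le j\le\deg B_\mu+2).
\end{equation}

\begin{thm}\label{thm:red}
One can compute $N$ from $\mathsf M$ so that the following statements are equivalent:
\begin{itemize}
\item[(0)] $\mathsf M$ does not halt.
\item[(1)] There exist $\delta\in(0,\delta_0]$ and $f\in\mathcal S_3$ such that $f-f_\delta$ vanishes to order $N$ at the origin, but fails to vanish to order $7$ at some point of $\Delta_*$.
\item[(2)] Problem \eqref{eq:test} is solvable for some test of order $N$.
\end{itemize}
\end{thm}

The tests of a machine can be listed effectively. If the solvable problems on $\D^3$ could also be listed, then by Theorem \ref{thm:red} so could the nonhalting machines. Hence Theorem \ref{thm:red} implies Theorem \ref{thm:main}.

\begin{proof}[Proof of {\rm(2)$\Rightarrow$(1)}]
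A Schur function which agrees with a Blaschke product of degree $r$ at $r+1$ points equals it. So a solution $f$ satisfies $f\circ\Lambda_\mu=B_\mu$. By the choice of $\mathcal M$, the series $f-f_\delta$ has no terms of weight less than $bN$ for the weights $(1,1,b)$. By the Schwarz lemma, it cannot vanish to order $7$ at $p$.
\end{proof}

\section{Degree bounds for interpolating functions}\label{S:rigid}

Consider formal Fourier series $K$ on a torus, with exponents in a translate of a pointed polyhedral cone. We write $\Re K\ge0$ if $\frac12(K+\bar K)$ is the Fourier series of a positive measure. If an integer direction $\gamma$ is strictly positive on the cone, then $K=\sum_{j\ge-J}K_j$ for some $J\ge0$, where $K_j$ is a trigonometric polynomial of weight $j$.

\begin{lem}\label{lem:slice}
We have $\Re K\ge0$ if and only if the same holds on every circle of direction $\gamma$. In that case
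\begin{equation}\label{eq:dom}
|K_j|\le2\Re K_0,\qquad j>J.
\end{equation}
Suppose also that $s$ is $1$ minus a nonconstant unimodular monomial of weight zero, and that $|s|^2$ divides $K_j$ for $j\le J$. Then $|s|^2$ divides $K$ and $\Re(K/|s|^2)\ge0$.
\end{lem}

\begin{proof}
Both positivity conditions say that the Fej\'er means of $\Re K$ in the direction $\gamma$, which are trigonometric polynomials, are nonnegative. The Fourier coefficients of a positive measure are bounded by the zeroth one, which gives \eqref{eq:dom}. Under the last hypothesis, every $K_j$ is $O(|s|^2)$, hence divisible by $|s|^2$. The Fej\'er means for the quotient are nonnegative where $s\ne0$, and therefore everywhere.
\end{proof}

In particular, positivity passes from $\T^3$ to every translate of a sheet. We shall also use the standard uniqueness theorem: a distribution on $\T$ whose spectrum is bounded below and which vanishes on an open arc is zero.

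\begin{proof}[Proof of {\rm(1)$\Rightarrow$(0)} in Theorem \ref{thm:red}]
We apply Lemma \ref{lem:slice} in finitely many explicit directions. Each application needs only that explicitly bounded initial parts of the series for $f$ and $f_\delta$ agree. Division does not spoil this, since the exponents of a quotient by $|s|^2$ lie in the convex hull of those of the dividend. Together with the explicit requirement in Step 2, this determines a computable $N$, independent of $\delta$.

\emph{Step 1: division by $|R|^2$.} The function $1-z^{-n-\deg R}f$ has nonnegative real part on $\T^3$. Every sheet contains a positive circle. Dividing successively by the factors of $|R|^2$, we obtain
$$f=z^{n+\deg R}(1-\delta|R|^2K),\qquad K\in z^{-n}\C[[z]],\quad\Re K\ge0.$$
The series $D=K-K^0$ has only terms of high total degree.

\emph{Step 2: $D$ vanishes on the sheets.} Use $(x,v)$ as coordinates on a sheet. By \eqref{eq:restr} and Lemma \ref{lem:slice}, there
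$$K=|Q'|^2|1-y|^2G\qquad\text{or}\qquad K=|Q'|^2|1+iy|^2G,$$
according as the sheet is main or auxiliary, and $\Re G\ge0$. The lowest exponent of $v$ in either multiplier is $-(\sigma'+\rho)-b(m+1+\tau)$. This is also the lowest possible exponent in $K$, and it comes only from the monomial $v^{-\sigma'-\rho}t^{-m-1-\tau}$. Hence $G=\sum_{j\ge0}G_j(x)v^j$. Moreover, there is one series $\tilde c(x)$ such that $G_0=\tilde c$ on every main sheet of the given type and $G_0=-i\tilde c$ on the auxiliary one.

Thus $\Re\tilde c$ and $\Im\tilde c$ are positive measures, and so is $\Im(c\tilde c)$. We require $N$ to be so large that $c(\tilde c-c\psi^2)$ has only positive exponents. Since $c^2\psi^2$ is real, $\Im(c\tilde c)$ has mass zero. So $c(\tilde c-c\psi^2)$ is real, and therefore $\tilde c=c\psi^2$.

On each sheet the marginal $\Re G_0$ of $\Re G$ now vanishes on an arc. The $G_j$ with $j\ge1$ vanish on that arc, hence identically. We conclude that $D$ vanishes on every sheet, so
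$$D=iz^{-n}Rg,\qquad f-f_\delta=-i\delta R^3g,\qquad g\in\C[[z]].$$

\emph{Step 3: the degree bound.} Fix a main sheet $S$. Let $\nu_\theta$ be the positive measure $\Re K$ on the translate of $S$ obtained by rotating $t$ through $\theta$. Its Fourier coefficients are uniformly bounded trigonometric polynomials in $\theta$, of degree at most linear in the index. Hence $\theta\mapsto\int\varphi\,d\nu_\theta$ is smooth for smooth $\varphi(x,v)$. If $\varphi\ge0$ is supported over $\T\setminus E$, this function has a minimum at $0$. The same applies to $K^0$. Therefore the real part of $\dot D=\partial_\theta D|_S$ vanishes over $\T\setminus E$ as a distribution.

The exponents of $v$ in $\dot D$ are bounded below. By the uniqueness theorem they are also bounded above. Now $\dot D$ is a monomial times $q(x)Q'g$, where $q$ is a polynomial with all its zeros on $\T$. It vanishes on the crossing circles. It also vanishes on the circles $y=1$ in $S$. Indeed, $\Re K^0=0$ there, so \eqref{eq:dom}, applied to $K$ and $K^0$, shows that $D$ vanishes there to second order.

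The roots in $v$ given by all these circles are distinct. Consequently $A=g/(1-y)$, a power series in $(v,t)$ over $\C((x))$, restricts on $S$ to a polynomial in $v$. Its coefficients are Laurent series with polynomially bounded coefficients. By \eqref{eq:ReD} and \eqref{eq:sharp},
\begin{equation}\label{eq:realA}
A=A^\sharp\quad\text{on $S$, for $x$ outside $E$ and a finite set}.
\end{equation}

We claim that $A$ agrees on all main sheets of type $k$ with one element of $\cP\otimes\C((x))$. Give $v,t$ the weights $1,b$, and consider the part of $A$ of weight $j$.
\begin{itemize}
\item If $j\le\beta$, its monomials already belong to $\cP$.
\item If $\beta<j<b\tau$, then $\cP$ contains $v^j(t/v^b)^l$ for at least $m$ consecutive values of $l$. These interpolate arbitrary data on the $m$ sheets.
\item If $j\ge b\tau$, take any $\C[x]$-linear relation satisfied by the values, on the $m$ sheets, of all monomials of weight $j$ in $\cP$. By the first case it holds for $A^\sharp$. By \eqref{eq:realA} it holds for $A$ on an arc, hence identically.
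\end{itemize}
This proves the claim. Lemma \ref{lem:res} now gives \eqref{eq:trace} for $k=1,2$.

\emph{Step 4: a balanced measure.} Fix a main crossing circle. Parametrize the parallel circles by two angles, each measuring a displacement within one of its two sheets. Both $\Re K$ and $\Re K^0$ vanish to second order in these angles. So the Hessian of $\Re K$, evaluated on any vector, is a positive measure on the circle. The Hessian of $\Re K^0$ is bounded, and that of $D$ has only a mixed entry $D_{12}$. Using the vectors $(1,\pm1)$, we see that $\Re D_{12}$ is a bounded function.

By \eqref{eq:ReD}, it equals $g-g^*$ times a nonzero trigonometric polynomial, which by (G) has no zeros on the segments. By \eqref{eq:realA} for both types and by (G), $g-g^*$ vanishes outside the segments and a finite set. Thus
$$\nu=(g-g^*)\Xi\big|_{\bigcup\Gamma_e}$$
has bounded density, and it is real by \eqref{eq:Xi}.

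Multiply \eqref{eq:trace} by a nonzero real trigonometric polynomial in $x$ which clears the denominators and annihilates the finitely supported part of $g-g^*$. Conjugation gives the same identities for $g^*$. Subtracting and using \eqref{eq:Xi}, we find that $\nu$ is balanced.

If $\mathsf M$ halts, then $\nu$ vanishes on $\Gamma_{e_*}$ by Lemma \ref{lem:bal}. So $\Re D_{12}=0$ on the boundary of $\Delta_*$. Since $D_{12}$ has only positive exponents, it is zero, and $g$ vanishes on $\Delta_*$. Then $R^3g$ vanishes to order $7$ along $\Delta_*$, contrary to (1).
\end{proof}

\section{Realization of balanced measures}\label{S:real}

We now reverse the preceding construction.

\begin{thm}\label{thm:real}
Suppose that $\mathsf M$ does not halt. Let $N'\in\mathbb N$ and let $Y_0\subset\T^3$ be finite. Then there exists $g\in\cA^{50}$ which vanishes to order $N'$ at the origin and to order $6$ on $Y_0$, is not identically zero on $\Delta_*$, and satisfies
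$$\Re(K^0+iz^{-n}Rg)\ge|R|^2\quad\text{on }\T^3.$$
\end{thm}

\begin{proof}
Every function below depends real-linearly on a measure $\nu$ in the space $\mathcal V$ of Lemma \ref{lem:bal}. Since $\dim\mathcal V=\infty$, we may impose finitely many linear conditions at each stage. We use this freedom to make functions vanish to high order at finitely many points. In particular, we can multiply a function of one variable by a fixed rational function and keep it holomorphic, at the cost of a fixed number of derivatives. We work with a large order of smoothness $r$. All losses of derivatives are independent of $r$.

A \emph{section} of a finite-dimensional $\C(x)$-space is a combination of basis vectors with holomorphic coefficients of this smoothness. If the space has an antilinear involution, a section is \emph{real} where it is fixed by the involution. Such a space has a real basis. A linear surjection which commutes with involutions has a right inverse which does so too, obtained by averaging.

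\emph{Step 1: the main sheets.} Put $\kappa=\nu/\Xi$ on the segments and $\kappa=0$ elsewhere on the main crossing circles. By \eqref{eq:Xi}, $\kappa^*=-\kappa$. Require all its Fourier coefficients in a large finite range to vanish, and let $g_0$ be its part with positive exponents on each circle. Then $g_0-g_0^*=\kappa$.

Since $\nu$ is balanced, $\tr_x(g_0\Xi_j)=\tr_x(g_0^*\Xi_j)$ for $|j|<\ell$. After clearing denominators, one side has only positive exponents and the other only negative ones. So both vanish. For each $k$, Lemma \ref{lem:res} provides a section $A$ of $\cP$, real off $E$, with $(1-y)A=g_0$ on the main crossing circles.

\emph{Step 2: the auxiliary sheets.} Let $\widetilde\cP$ be the restriction of $\cP$ to the auxiliary sheet. It consists of all polynomials in $v$ of degree at most $\beta+b\tau$. By Lagrange interpolation at the $\sigma'+b(m+1)$ roots of $Q'$, choose a section $\tilde A$ of $\widetilde\cP$ such that
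$$(1+iy)\tilde A=(1-y')A'\quad\text{where }W'=0,\qquad\tilde A=0\quad\text{where }H'=0.$$
By (G), these data are fixed by $*$ when $x\in E$. By \eqref{eq:sharp}, we can take $e^{-i\pi/4}\tilde A$ real on $E$.

We next arrange that $A\equiv\tilde A\pmod{v^{bm}}$ on the auxiliary sheet, changing both only by multiples of $Q'$. The multiples of $Q'$ in $\cP$ restrict to the space $\widetilde\cP_0$ of products of $Q'$ with polynomials of degree at most $bm-2+b(\tau-m-1)$. This degree is at least $bm-1$, and $Q'$ is invertible modulo $v^{bm}$. So $\widetilde\cP_0$ has a section $G\equiv\tilde A-A\pmod{v^{bm}}$.

It suffices to write $G=G_1+G_2$, with $G_1$ real off $E$ and $e^{-i\pi/4}G_2$ real on $E$. We then add a lift of $G_1$ to $A$ and subtract $G_2$ from $\tilde A$. In a real basis this is a scalar problem. Let $\Psi=e^{i\pi/4}/\Phi$, and require $G$ to vanish to high order at the endpoints of $E$. Take
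$$G_1=\Psi h,\qquad h\text{ holomorphic},\quad \Re h(0)=0,\quad\Im h=1_E\Im(G/\Psi)\text{ on }\T.$$
Then $G_1$ and $G_2=G-G_1$ have the required reality properties. Further vanishing conditions on $h$ at the endpoints put both in $\cA^r$.

On the auxiliary sheet, $W$ is $v^{bm}$ times a nonzero polynomial in $x$, and $y$ is divisible by $v^{bm}$. We can therefore define a polynomial in $(v,t)$ by
$$g_k=(1-y)A+W\cdot\left[\frac{(1+iy)\tilde A-(1-y)A}{W}\right]_{t=\eta_0v^b}.$$
We require its coefficients to vanish to high order at $x=0$. By construction, $g_1=g_2$ on all crossing circles, hence on the disks they bound.

\emph{Step 3: gluing.} We claim that $g_1-g_2=Q_1u_1+Q_2u_2$ with $u_1,u_2\in\cA^{r-O(1)}$.

The variety $Q_1=Q_2=0$ consists of the complexified crossing circles and the $z_3$-axis. For $k=1,2$, the ideal $(Q_1,Q_2)$ therefore contains a product of a power of $z_k$ and binomials $z_k^p-\eta z_3^q$ with $|\eta|=1$. Division with remainder by such a binomial, carried out on Taylor series, costs a bounded number of derivatives. It reduces $g_1-g_2$ to a polynomial in $z_1,z_2$ with coefficients depending on $z_3$.

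Since $a<b$, the leading terms of $Q_1,Q_2$ in total degree in $z_1,z_2$ are constant multiples of $z_2^{b(m+1)},z_1^{b(m+1)}$. So we can reduce further to a remainder of degree less than $b(m+1)$ in each of $z_1,z_2$.

For generic $z_3\in\D$, the common zeros of $Q_1,Q_2$ other than $(0,0)$ are simple, and $g_1-g_2$ vanishes at them. At $(0,0)$ it vanishes to as high an order as we have chosen. The remainder thus belongs to $(Q_1,Q_2)$, and so it is zero. This proves the claim. Put
\begin{equation}\label{eq:glue}
g=g_1-Q_1u_1=g_2+Q_2u_2.
\end{equation}

\emph{Step 4: positivity.} We show that, after finitely many further conditions,
\begin{equation}\label{eq:prod}
|g-g^*|^2\le CV_1V_2\quad\text{on }\T^3.
\end{equation}
Let $Y$ be the finite set of points of the crossing circles through which a third sheet passes, or at which some $1-y_k$, $1+iy_k$ or $c_k\psi_k$ vanishes. Let $\mathsf d$ be the distance to $Y$.

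For $x\in E$, the Laurent polynomial $g_k-g_k^*$ in $(v,t)$ is both $O(|H|)$ and $O(|1-y|+|W|)$. For $x\notin E$ it is both $O(|W|)$ and $O(|1+iy|+|H|)$. The constants are proportional to the size at $x$ of the coefficients in the definition of $g_k$. Moreover $\psi^{1/4}=O(|H|+|W|)$. Make those coefficients vanish to high order at the zeros of $c\psi$ and at the $x$-coordinates of $Y$, and make $u_1,u_2$ vanish to high order on $Y$. By \eqref{eq:glue}, for any prescribed $M$ we obtain
$$|g-g^*|^2\le C\mathsf d^MV_k\quad(k=1,2),\qquad|\nabla^2(g-g^*)|\le C\mathsf d^M.$$

Fix a small $\varepsilon>0$. These bounds give \eqref{eq:prod} unless both $V_k$ are less than $\varepsilon\mathsf d^M$. At such a point $z$, some factor $s_k$ of each $Q_k$ has modulus less than $(\varepsilon\mathsf d^M)^{1/(2m+2)}$. By transversality, $z$ is within a constant multiple of this distance from a crossing circle. Take $M$ large and $\varepsilon$ small, depending only on $K^0$. Then the other factors of $R$, and all the functions defining $Y$, are bounded below in modulus at $z$ by a constant times a fixed power of $\mathsf d$.

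The smallness of $V_1$ and $V_2$ now forces both sheets to be lossless near $z$, in a ball of radius comparable to $\mathsf d$. In this ball $g-g^*$ vanishes on both sheets. Hence
$$|g-g^*|\le C\mathsf d^M|s_1s_2|\le C|R|\le C(V_1V_2)^{1/2},$$
which proves \eqref{eq:prod}.

Finally, take $r$ large enough for all these steps and impose the required vanishing at $0$ and on $Y_0$. Choose $\nu\ne0$ in the remaining subspace. Then $g$ is not identically zero on $\Delta_*$, because $\nu\ne0$ on $\Gamma_{e_*}$. By \eqref{eq:ReD} and \eqref{eq:prod},
$$|\Re(iz^{-n}Rg)|\le C\big(|Q_2|^2V_1+|Q_1|^2V_2\big).$$
By \eqref{eq:lower}, a small positive multiple of $g$ has all the stated properties.
\end{proof}

\section{Passage to simple nodes}\label{S:nodes}

It remains to make the function just constructed inner on finitely many disks through the origin.

\begin{proof}[Proof of {\rm(0)$\Rightarrow$(2)} in Theorem \ref{thm:red}]
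For generic $\mu$, the circle $\Lambda_\mu(\T)$ misses the sheets with $a=0$. It meets a sheet with $a>0$ transversally in $a$ points, where $x^a$ is a constant times a nontrivial character of $\mu$. By \eqref{eq:short}, there is a nonempty open set of $\mu$ for which all these points are distinct and lie in lossless parts. Choose $\mathcal M$, as required for a test, among the points of finite order in this set. Let $Y_0$ be the set of the resulting intersection points.

Apply Theorem \ref{thm:real} with $N'$ large in terms of $N$, $\mathcal M$ and $R$. Put $K=K^0+iz^{-n}Rg$, take a rational $\delta\in(0,\delta_0]$ with $\delta|K|^2\le1$, and let
$$f=z^{n+\deg R}(1-\delta|R|^2K)=f_\delta-i\delta R^3g.$$
By \eqref{eq:gap}, the quotient $(1-|f|^2)/|R|^4$ is at least $\delta$. It is $C^3$ near the circles $\Lambda_\mu(\T)$, because $\Re K$ is nonnegative and vanishes on the lossless parts.

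We first make $f$ polynomial to second order along the disks. Use the coordinates $(\zeta,\mu)$. At $\mu\in\mathcal M$, approximate each $\mu$-derivative of $f$ of order at most $2$ by a polynomial in $\zeta$, with an error of the form $\zeta^M(R\circ\Lambda_\mu)^6$ times a small function in $\cA^3$. This is done by Hermite interpolation followed by polynomial approximation. The polynomial approximating $f$ itself can be given algebraic coefficients, since for large $N'$ its Hermite data are those of $f_\delta$.

Dividing the errors by $R^4$ gives small $2$-jets in $\mu$ with coefficients in $\zeta^M\cA^3$. Interpolate these jets using fixed polynomials in $\mu=(z_2/z_1,z_3/z_1^b)$. If $M$ is large, the result is a small function $u\in\cA^3$ vanishing to order $bN$ at the origin. Put
$$h=f+R^4u,\qquad w=(1-|h|^2)/|R|^4\ge\delta/2.$$
The $2$-jets of $h$ along the disks are polynomial in $\zeta$. Those of $w$ along the circles are rational. Their only possible poles, apart from $0$ and $\infty$, lie on $\T$, and these are excluded because $w$ is $C^3$ there. Hence there are trigonometric polynomials $P_1,P_2$ with
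\begin{equation}\label{eq:jets}
P_1=\bar h+O(\varsigma^{3/2}),\qquad P_2=w+O(\varsigma^{3/2})
\end{equation}
near the circles. Here $\varsigma$ is a trigonometric polynomial in $\mu$, with $0\le\varsigma\le1$, comparable to the squared distance to $\mathcal M$.

For integers $M_1,M_2\ge1$ and a root of unity $\eta$, set
\begin{equation}\label{eq:F}
\Theta=\eta(z_1z_2z_3)^{M_2}(1-\varsigma)^{M_1},\qquad F=h+\frac{|R|^4P_2\Theta}{1+P_1\Theta}.
\end{equation}
On $\T^3$, the quantity $|1+P_1\Theta|^2(1-|F|^2)/|R|^4$ equals
$$w|1+P_1\Theta|^2-2\Re\big(\overline{h(1+P_1\Theta)}\,P_2\Theta\big)-|R|^4|P_2\Theta|^2.$$
If $P_1,P_2$ are replaced by $\bar h,w$, this becomes $w(1-|\Theta|^2)\ge w\varsigma$. By \eqref{eq:jets}, it is at least $w\varsigma/2$ in a neighborhood of the circles which does not depend on $M_1,M_2,\eta$. Outside that neighborhood it is bounded below by a positive constant when $M_1$ is large.

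In the same way, $|P_1\Theta|\le1$, with equality only on $Y_0$. Take $M_2$ so large that $P_1\Theta$ and $z^{-2\deg R}P_2\Theta$ are polynomials vanishing to order $bN$ at the origin. Choose $\eta$ so that $P_1\Theta\ne-1$ on $Y_0$. Then $1+P_1\Theta$ has positive real part on $\overline\D^3$. Thus $F\in\mathcal S_3$, and
\begin{equation}\label{eq:slack}
1-|F|^2\ge C^{-1}\varsigma|R|^4\quad\text{on }\T^3.
\end{equation}
On each circle, $F=(h+\Theta)/(1+\bar h\Theta)$. So $B_\mu=F\circ\Lambda_\mu$ is a finite Blaschke product with algebraic coefficients, and it agrees with $f_\delta\circ\Lambda_\mu$ to order $bN$.

Choose an algebraic point $p\in\Delta_*$ at which $g\ne0$ and $R$ vanishes to order exactly $2$. Since $F-f$ is divisible by $R^4$, the function $F-f_\delta$ vanishes at $p$ to order exactly $6$. Hence there is an algebraic point $\tilde p$ near $p$, outside the disks and with $R(\tilde p)\ne0$, such that
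$$|F(\tilde p)-f_\delta(\tilde p)|>2\varrho(p,\tilde p)^7.$$
Let $P$ be a polynomial vanishing on the disks but not at $\tilde p$. By \eqref{eq:slack}, adding a small multiple of $R^4P^2$ keeps $F$ in $\mathcal S_3$. We use this to make $\tilde w=F(\tilde p)$ algebraic while keeping the strict inequality. We have obtained a test of order $N$ whose problem is solved by $F$. This completes the proofs of Theorems \ref{thm:red} and \ref{thm:main}.
\end{proof}

\section{Some remarks}

\subsection{} Theorem \ref{thm:main} excludes every criterion on the tridisk which asserts the existence of a finite, effectively checkable certificate, even one of unbounded size. Examples are the feasibility of some member of a computable sequence of linear matrix inequalities, and the existence of a rational inner solution of some degree, which is asked about in \cite[Section 3]{Kn3}. By contrast, interpolation in the Schur--Agler class is decidable for every $d$.

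\subsection{} Restricting to scalar multiples of the identity as values shows that Theorem \ref{thm:main}(2) also fails on $\D^3$ for matrix-valued problems of any fixed square size. Cayley transformations, as in \cite{BKV}, carry the result to functions with nonnegative real part on the tridisk or on the right poly-halfplane $\Pi^3$.

\subsection{} The number of nodes in our problems is unbounded. We do not know whether solvability on the tridisk is decidable for each fixed number of nodes, even for four.

\end{document}
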